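# On split reduction of semi-abelian varieties

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$ of characteristic $p\geqslant0$. Let $G$ be a semi-abelian variety over $K$, $\mathcal G$ its Néron model (locally of finite type), and $\Phi(G)$ the finitely generated group of components of $\mathcal G_k$. One says that $G$ has *split reduction* if the sequence
$$0\to\mathcal G_k^\circ(k)\to\mathcal G_k(k)\to\Phi(G)\to0$$
splits. For $p>0$ this can fail, already for elliptic curves. Liu and Lorenzini [LL, §6] asked whether every tame extension whose degree exceeds a bound depending only on $\dim G$ restores the splitting. Hertgen settled the case of Jacobians:

**1.1 Theorem** [He] *For each $g$ there is a constant $c$ such that the Jacobian of a smooth proper geometrically connected $K$-curve of genus $g$ has split reduction over every tame extension of $K$ of degree greater than $c$.*

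The proof relies on regular models of curves. In this paper we answer the question in general.

**1.2 Theorem** *For each $g$ there is a constant $c(g)$, independent of $K$ and $p$, such that every semi-abelian $K$-variety of dimension $g$ has split reduction over every tame extension of $K$ of degree at least $c(g)$.*

We deduce this from a finiteness theorem for tame base change. Throughout, $d$ denotes a positive integer not divisible by $p$. Let $K_d$ be the extension of $K$ of degree $d$, $R_d$ its valuation ring, and $\mathcal G(d)$ the Néron model of $G_{K_d}$. Write the cokernel of $\operatorname{Lie}\mathcal G\otimes R_d\to\operatorname{Lie}\mathcal G(d)$ as a sum of cyclic modules of lengths $c_1(d)\leqslant\dots\leqslant c_g(d)$. Edixhoven's *jumps* of $G$ are the real numbers $j_i=\lim_d c_i(d)/d$; see [Ed] and [HN, Chapter 6].

**1.3 Theorem** *For each $g$ there is an integer $N=N(g)\geqslant1$, independent of $K$ and $p$, such that the following hold for every semi-abelian $K$-variety $G$ of dimension $g$.*

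(a) *The jumps of $G$ lie in $N^{-1}\mathbb Z$.*

(b) *For $d\geqslant N$, the kernel of $\mathcal G_k\to\mathcal G(d)_k$ is the unipotent radical of $\mathcal G_k^\circ$. Its dimension is the number of non-zero jumps.*

(c) *If $p>0$ and $a=\gcd(d,N)$, then $\Phi(G_{K_a})\to\Phi(G_{K_d})$ is bijective on $p$-primary torsion.*

**1.4 Corollary** *Only finitely many tuples of jumps occur in each dimension. The tame base change conductor $\sum j_i$ is zero if $G$ has semi-abelian reduction, and is at least $1/N(g)$ otherwise.*

Edixhoven asked whether the jumps are rational [Ed, 5.4.5]. The cases in the literature are tamely ramified groups [Ed, HN], Jacobians [Ha, EHN, KMW], semi-abelian Jacobians [Ov], and, by recent work of Overkamp and Vanni [OV], unirational groups and abelian varieties with potentially totally multiplicative reduction. Rationality alone does not give Theorem 1.2. The essential point of (a) is that the denominator depends only on $g$, and this is false for unipotent groups (7.1). Our constants come from a compactness argument, and we give no formula for them.

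The method has a parallel in the work of Prasad and Yu on quasi-reductive group schemes [PY]. Smoothening does not commute with ramified base change. Using a theorem of Raynaud, they replace it by normalization, which is smooth after a finite extension and from then on commutes with base change [PY, 3.3, 3.4]. They then study the original model through an inseparable isogeny and the weight decomposition of additive subgroups [PY, 4.3, 8.6].

An arbitrary finite extension would destroy the information we want. We therefore adjoin only roots of a uniformizer, of all orders, and keep the resulting grading. Normalization is replaced by two operations on additive functions: extracting $p$-th roots and taking homogeneous components. The outcome is again a smooth model, and it controls all the $\mathcal G(d)$ at once. A logarithmic Néron model serving this purpose was anticipated in [EHN].

Two ideas are borrowed. Lemma 3.4 and Proposition 3.5 adapt the degree estimate and the use of multiplication by $p$ in the work of Blickle, Mustață and Smith on $F$-thresholds [BMS]. Ultraproducts are used to obtain bounds as in [DS].

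Section 2 introduces graded models, and Section 3 gives the basic construction. Section 4 carries graded models along isogenies of degree $p$, and Section 5 shows that this can be done uniformly. The theorems are proved in Section 6. Section 7 contains two examples.

## 2 Graded models

**2.1 Notation** Fix a uniformizer $\pi$, with $v(\pi)=1$, and a compatible system of powers $\pi^\alpha$, $\alpha\in\mathbb Q$. For every $n\geqslant1$, *divisible by $p$ or not*, put $R_n=R[\pi^{1/n}]$ and $K_n=\operatorname{Frac}R_n$. Put
$$\mathcal O=\bigcup_nR_n,\qquad K_\infty=\bigcup_nK_n,\qquad K^t=\bigcup_dK_d.$$
The decomposition $K_\infty=\bigoplus_{\alpha\in\mathbb Q/\mathbb Z}K\pi^\alpha$ makes these into graded rings. The grading on $R_n$ is an action of $\mu_n$, and $\operatorname{Spec}K_n\to\operatorname{Spec}K$ is a $\mu_n$-torsor.

**2.2 Definition** Let $G$ be a smooth connected commutative $K$-group. A *graded model of level $n$* of $G$ is a smooth separated $R_n$-group scheme $H$ of finite type with generic fiber $G\otimes K_n$, such that the action of $\mu_n$ on $G\otimes K_n$ through $K_n$ extends to $H$. Its group of *tame points* is
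$$H^t=H(\mathcal O)\cap G(K^t).$$

We freely replace $n$ by a multiple and regard $H$ as an $\mathcal O$-scheme. Since $H$ is quasi-projective [BLR, 6.4, Theorem 1], it is covered by $\mu_n$-stable affine open subschemes, which we call *charts*. The ring $\mathcal O[V]$ of a chart $V$ is graded, and $\mathcal O[V][1/\pi]=K[U]\otimes K_\infty$ for an affine open $U\subset G$. The group $H^t$ is stable under $\operatorname{Gal}(K^t/K)$.

**2.3 Lemma** *Let $\Sigma\subset H^t$ be Galois stable, and let $V$ be a chart. If $f\in\mathcal O[V][1/\pi]$ takes integral values on $\Sigma\cap V(\mathcal O)$, then so do its homogeneous components.*

PROOF. Let $x\in\Sigma\cap V(\mathcal O)$. Choose $m=dq$, with $q$ equal to $1$ or a power of $p$, such that $V$ and $f$ are defined at level $m$ and $x\in G(K_d)$. The group $\mu_d(R)$ acts on $K_m$ and preserves $\Sigma\cap G(K_d)\cap V(R_m)$. Hence $(\sigma f)(x)=\sigma(f(\sigma^{-1}x))$ is integral for all $\sigma\in\mu_d(R)$, and the eigencomponents of $f$ are integral at $x$.

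An eigencomponent has the form $\sum f_\alpha\pi^\alpha$ with $f_\alpha\in K[U]$, where the $\alpha$ are distinct modulo $\mathbb Z$ and lie in one coset of $q^{-1}\mathbb Z$. The non-zero terms $f_\alpha(x)\pi^\alpha$ have distinct valuations modulo $d^{-1}\mathbb Z$. So each of them is integral. ∎

**2.4 Lemma** *Let $H$ have level $n$, and let $m$ be a common multiple of $n$ and $d$. Then*
$$H_{(d)}=(\operatorname{Res}_{R_m/R_d}H_{R_m})^{\mu_{m/d}}$$
*is a smooth separated $R_d$-model of $G_{K_d}$, with*
$$H_{(d)}(R_d)=H^t\cap G(K_d),\qquad\operatorname{Lie}H_{(d)}=\operatorname{Lie}H\cap(\operatorname{Lie}G\otimes K_d).$$
*Its special fiber has the same group of components as $H_k^{\mu_{m/d}}$.*

PROOF. The Weil restriction is smooth and separated [BLR, 7.6]. The fixed scheme of a diagonalizable group on it is smooth, and its Lie algebra consists of the invariants [CGP, A.8.10]. Descent along the torsor $K_m/K_d$ identifies the generic fiber and gives the two formulas.

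The special fiber of the Weil restriction maps onto $H_k$. The kernel has a stable filtration whose quotients are the linear representations $\operatorname{Lie}H_k\otimes\pi^{i/m}$, $0<i<m/d$. These have no higher $\mu_{m/d}$-cohomology. So the special fiber of $H_{(d)}$ maps onto $H_k^{\mu_{m/d}}$, and the kernel is an iterated extension of vector groups. ∎

**2.5 Lemma** (i) *Let $\mathcal X\to\mathcal Y$ be a homomorphism of smooth separated $R_d$-models of $G_{K_d}$ extending the identity, with $\mathcal X$ of finite type. If $\mathcal X(R_d)$ contains a subgroup of finite index of $\mathcal Y^\circ(R_d)$, then $\mathcal X\to\mathcal Y$ is an open immersion.*

(ii) *If $H_1,H_2$ are graded models of $G$ with $H_1^t\subset H_2^t$, then $\operatorname{Lie}H_1\subset\operatorname{Lie}H_2$.*

PROOF. (i) The image of $\mathcal X_k$ has dimension $\dim G$, so the morphism is quasi-finite. Apply Zariski's main theorem.

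(ii) Let $\mathcal X$ be the group smoothening [BLR, 7.1, Theorem 5] of the closure of the diagonal in $H_{1,(d)}\times H_{2,(d)}$. By (i) it is open in $H_{1,(d)}$, so $\operatorname{Lie}H_{1,(d)}\subset\operatorname{Lie}H_{2,(d)}$. Thus, for $X\in\operatorname{Lie}G$, the relation $\pi^\alpha X\in\operatorname{Lie}H_1$ implies $\pi^\alpha X\in\operatorname{Lie}H_2$ whenever $\alpha\in\bigcup_dd^{-1}\mathbb Z$. By density it does so for all rational $\alpha$. Both lattices are graded, so this suffices. ∎

## 3 Roots of additive functions

In this section $p>0$, $H$ is a graded model of level $n$, and $\omega$ is its graded $\mathcal O$-module of invariant differentials. If $\operatorname{char}K=p$, then $v(p)=\infty$.

**3.1 Frobenius** Let $\tau$ be rational with $0<\tau\leqslant v(p)$. The $p$-th power map is an isomorphism $\mathcal O/\pi^{\tau/p}\to\mathcal O/\pi^\tau$. For a smooth $\mathcal O$-algebra $A$, the map
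$$A/\pi^{\tau/p}\to A/\pi^\tau,\qquad f\mapsto f^p,$$
is therefore the relative Frobenius. It is injective, and by Cartier's theorem its image is the kernel of the differential $\mathrm d$. Injectivity also shows that if $f^p$ is homogeneous of degree $\beta$, then the degree $\gamma$ of each non-zero homogeneous component of $f$ satisfies $p\gamma=\beta$ in $\mathbb Q/\mathbb Z$.

**3.2 Dilatations** Assume now that $\tau\in n^{-1}\mathbb Z$ and $0<\tau<v(p)$. Let $M_\tau$ be the graded module of global sections $\eta$ of $\pi^{-\tau}\mathcal O_H/\mathcal O_H$ which satisfy $\eta(xy)=\eta(x)+\eta(y)$ on $H\times H$. The differential of such a section is invariant. Applying 3.1 to $H$ and $H\times H$, we get an exact sequence
$$0\to M_{\tau/p}\xrightarrow{\ \eta\mapsto\eta^p\ }M_\tau\xrightarrow{\ \mathrm d\ }\pi^{-\tau}\omega/\omega.$$
A submodule $\Lambda\subset M_\tau$ is *root-closed* if it contains every $\eta\in M_{\tau/p}$ with $\eta^p\in\Lambda$.

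For a finitely generated graded submodule $\Lambda$, let $H[\Lambda]$ be the spectrum of the $\mathcal O_H$-subalgebra of $\mathcal O_H[1/\pi]$ generated by local lifts of the elements of $\Lambda$. On flat $\mathcal O$-schemes it represents the subgroup functor of $H$ where all $\eta\in\Lambda$ vanish. Hence it is a flat group scheme of finite type, with the same generic fiber as $H$; compare [PY, 7.2–7.4].

**3.3 Lemma** *If $\Lambda$ is root-closed, then $H[\Lambda]$ is smooth, and hence is a graded model.*

PROOF. By the theory of elementary divisors, there are generators $\eta_1,\dots,\eta_m$ of $\Lambda$, not necessarily homogeneous, and part of a basis $\omega_1,\dots,\omega_r$ of $\omega$, such that
$$\mathrm d\eta_i=\pi^{-b_i}\omega_i\ \text{ with }b_i>0\quad(i\leqslant r),\qquad\mathrm d\eta_i=0\quad(i>r).$$
Put $b_i=0$ for $i>r$. Each $\pi^{b_i}\eta_i$ is killed by $\mathrm d$. So it equals $\lambda_i(\eta)^p$, where $\lambda_i$ is a linear form over $\mathcal O$ and $\lambda_i(\eta)\in M_{\tau/p}$.

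On a chart $V=\operatorname{Spec}A$, choose lifts $y_i$ of the $\eta_i$. Then $u_i=\pi^{b_i}y_i-\lambda_i(y)^p$ lies in $A$. We have $\mathrm d(\lambda_i(y)^p)\in p\pi^{-\tau}\Omega^1_{A/\mathcal O}$ and $\tau<v(p)$. Hence, for $i\leqslant r$, the forms $\mathrm du_i$ and $\omega_i$ agree on $V_k$.

Let $X\subset V\times\mathbb A^m$ be defined by
$$\pi^{b_i}Y_i-\lambda_i(Y)^p-u_i=0\qquad(1\leqslant i\leqslant m).$$
On the special fiber, the differentials of these equations are $-\omega_i$ for $i\leqslant r$ and $\mathrm dY_i-\mathrm du_i$ for $i>r$. They are everywhere independent. So $X$ is smooth of relative dimension $\dim G$ along its special fiber.

Work at a finite level where all these data are defined. The scheme $\operatorname{Spec}A[y]$ is a flat closed subscheme of $X$ of the same relative dimension. At a closed point of its special fiber, its local ring is a quotient of a regular local ring of the same dimension. The two rings therefore coincide. ∎

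**3.4 Lemma** *Let $\xi_1,\dots,\xi_r\in M_\tau$ be homogeneous with degrees in $n^{-1}\mathbb Z$. They lie in a root-closed submodule $\mathcal L\subset M_\tau$ generated by finitely many homogeneous elements with degrees in $n^{-1}\mathbb Z$.*

PROOF. Cover $H_k$ by finitely many charts of level $n$. On each chart $V$, choose homogeneous generators $x_1,\dots,x_s$ of $R_n[V]$ which include lifts of the $\pi^\tau\xi_i$.

The relative Frobenius of $V$ over $R_n/p$ is finite and faithfully flat, so the corresponding ring map has a linear retraction $\rho$. Let $C\geqslant1$ bound the degrees of polynomials representing the $\rho(x^\nu)$, where $0\leqslant\nu_i<p$, on all the charts. After base change, $\rho$ becomes an additive map $\mathcal O[V]/\pi^\tau\to\mathcal O[V]/\pi^{\tau/p}$ with $\rho(1)=1$ and $\rho(f^ph)=f\rho(h)$.

Modulo $\pi^\tau$, a polynomial of degree $\leqslant2C$ can be written as $\sum f_\nu^px^\nu$ with $\deg f_\nu\leqslant2C/p$. Its image under $\rho$ thus has degree $\leqslant2C/p+C\leqslant2C$.

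Let $\mathcal L$ consist of the $\eta\in M_\tau$ such that $\pi^\tau\eta$ is represented on each chart by a polynomial of degree $\leqslant2C$. Since $\rho(f^p)=f$, this module is root-closed. It is graded, and it arises by flat base change from level $n$. As $R_n$ is a discrete valuation ring, $\mathcal L$ is generated by $\ell$ homogeneous elements, where $\ell$ is the total number of monomials of degree $\leqslant2C$ on the charts. ∎

**3.5 Proposition** *With this notation, there is a finitely generated graded root-closed submodule $\Lambda\subset\mathcal L$ containing the $\xi_i$, such that $H[\Lambda]$ is a graded model of level $n\cdot(p^{\ell+1})!$ and*
$$H[\Lambda]^t=\{x\in H^t:\xi_i(x)=0\text{ in }K_\infty/\mathcal O\text{ for all }i\}.$$

PROOF. Choose a graded surjection $q:P\to\mathcal L$, with $P$ free on $\ell$ homogeneous elements of degrees in $n^{-1}\mathbb Z$. Lift $\mathrm d\circ q$ to a graded map $\partial:P\to\pi^{-\tau}\omega$. Let $Q$ be the part of degree zero of $P[1/\pi]$, a $K$-vector space of dimension $\ell$.

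A *valuation* on $Q$ will mean a function $w:Q\to\mathbb R\cup\{\infty\}$, finite away from $0$, with $w(cx)=v(c)+w(x)$ and $w(x+y)\geqslant\min(w(x),w(y))$. It defines a graded module $P_w$, whose homogeneous elements are the $\pi^{-\alpha}x$ with $x\in Q$, $\alpha\in\mathbb Q$ and $\alpha\leqslant w(x)$.

The lattices $q^{-1}(\sum\mathcal O\xi_i)$ and $P$ correspond to valuations $w_0\leqslant w_1$ with values in $n^{-1}\mathbb Z$. The function $w_\partial(x)=\sup\{\alpha:\pi^{-\alpha}\partial x\in\omega\}$ has values in $n^{-1}\mathbb Z\cup\{\infty\}$.

Call $w$ *admissible* if $w_0\leqslant w\leqslant w_1$ and $\Lambda_w=q(P_w)$ is root-closed. The valuation $w_1$ is admissible. An infimum of valuations corresponds to the intersection of the modules $P_w$, and these all contain $\ker q$. So there is a least admissible valuation, which we now denote by $w$.

Let $S\subset\mathbb R$ be the union of $n^{-1}\mathbb Z$ and the cosets $w(x)+n^{-1}\mathbb Z$, $x\neq0$. Vectors whose values are distinct modulo $\mathbb Z$ are linearly independent, so $S$ consists of at most $\ell+1$ cosets.

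**Claim.** $pS\subset S$.

Otherwise some value $\alpha$ of $w$ has $p\alpha\notin S$. In particular $\alpha\notin n^{-1}\mathbb Z$. Choose a rational $\varepsilon>0$, smaller than all gaps in $S$, such that $2p\varepsilon<\operatorname{dist}(p\alpha,S)$. Put $w'(x)=w(x)-\varepsilon$ if $w(x)\in\alpha+\mathbb Z$, and $w'(x)=w(x)$ otherwise. This change preserves the order of the values, so $w'$ is a valuation. Moreover $w_0\leqslant w'$ and $\pi^\varepsilon\Lambda_w\subset\Lambda_{w'}$.

We show that the $p$-th root $\eta$ of any element of $\Lambda_w\cap\ker\mathrm d$ lies in $\Lambda_{w'}$. By additivity we may assume that $\eta^p=q(\pi^{-\beta}x)$, with $x\neq0$ and
$$\beta\leqslant\beta_0:=\min(w(x),w_\partial(x))\in S.$$

Suppose first that $\beta+p\varepsilon\leqslant\beta_0$. The root $\eta_1$ of $q(\pi^{-\beta-p\varepsilon}x)$ lies in $\Lambda_w$, and so $\eta=\pi^\varepsilon\eta_1\in\Lambda_{w'}$.

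Otherwise $\beta$ is within $p\varepsilon$ of $S$. As $\eta\in\Lambda_w$, each non-zero homogeneous component of $\eta$ has the form $q(\pi^{-\gamma}y)$ with $\gamma\leqslant w(y)$. By 3.1, $p\gamma\equiv\beta$ modulo $\mathbb Z$. If $\gamma>w'(y)$, then $\gamma$ is within $\varepsilon$ of $\alpha+\mathbb Z$. This would put $p\alpha$ within $2p\varepsilon$ of $S$, which is excluded. So again $\eta\in\Lambda_{w'}$.

Thus $w'$ is admissible, contradicting the minimality of $w$. The claim follows.

Consequently, for each $\alpha\in S$ there are $0\leqslant a<b\leqslant\ell+1$ with $(p^b-p^a)\alpha\in n^{-1}\mathbb Z$. Hence $\Lambda=\Lambda_w$ is defined at level $n\cdot(p^{\ell+1})!$, and is generated by $\ell$ homogeneous elements. By Lemma 3.3, $H[\Lambda]$ is a graded model.

Let $\Sigma$ be the set of tame points where the $\xi_i$ vanish. It is Galois stable and contains $H[\Lambda]^t$. Let $\Lambda'$ consist of the elements of $\mathcal L$ vanishing on $\Sigma$. This module is root-closed, and it is graded by Lemma 2.3. If $\eta\in\mathcal L$ and $\pi^\varepsilon\eta\in\Lambda'$ for all $\varepsilon>0$, then $\eta\in\Lambda'$. So $\Lambda'$ is the module attached to the admissible valuation
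$$x\mapsto\sup\{\alpha:\pi^{-\alpha}x\in q^{-1}\Lambda'\}.$$
Therefore $\Lambda\subset\Lambda'$, which means that $\Sigma\subset H[\Lambda]^t$. ∎

## 4 Isogenies of degree $p$

**4.1 Lemma** *Let $H$ be a graded model of $G$ with connected special fiber, and let $E$ be a commutative extension of $G$ by $\mathbb G_m$. Then $E$ has a graded model of the same level which is an extension of $H$ by $\mathbb G_m$.*

PROOF. Let $D_+-D_-$ be the divisor of a rational section of $E\to G$, with $D_\pm$ effective. The closures of $D_\pm\otimes K_n$ in the regular scheme $H$ are $\mu_n$-stable Cartier divisors. They define a graded line bundle $\mathcal F$ extending the one attached to $E$. Multiply $\mathcal F$ by a power of $\pi^{1/n}$ so that the identity of $E$ generates it along the identity section.

The group law of $E$ gives an isomorphism $\mathrm{mult}^*\mathcal F\simeq\mathcal F\boxtimes\mathcal F$ on the generic fiber. Its divisor is a multiple of the irreducible special fiber of $H\times H$. It does not meet the identity section, so it is zero. Hence the group law extends to the $\mathbb G_m$-torsor of $\mathcal F$. The same argument applies to the inverse. ∎

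**4.2 Proposition** *Let $u:G'\to G$ be an isogeny of semi-abelian varieties with kernel $Z$. Assume that $Z\simeq\mu_p$, or that $\operatorname{char}K=p$ and $Z$ is $\mathbb Z/p$ or $\alpha_p$. Let $H$ be a graded model of $G$ with connected special fiber. Then $G'$ has a graded model $H'$ with*
$$H'^t=\{x\in G'(K^t):u(x)\in H^t\}.$$

PROOF. *Step 1: an ambient group.* Write $Z=\ker(\psi:J\to J)$. Here $J=\mathbb G_m$ and $\psi(z)=z^p$, or $J=\mathbb G_a$ and $\psi(z)$ is $z^p-z$ or $z^p$. The group $E=(G'\times J)/Z$ is an extension of $G$ by $J$. The map $\psi$ induces a surjection $\phi:E\to J$ with kernel $G'$. Since $G'$ is smooth, $\mathrm d\phi\neq0$.

If $J=\mathbb G_m$, let $\mathcal E$ be the model given by Lemma 4.1. Its special fiber is irreducible and $\phi$ equals $1$ at the identity, so $\phi$ is a unit on $\mathcal E$. Put $f=\phi-1$.

If $J=\mathbb G_a$, take a finite cover of $H$ by charts $V$, with generic fibers $U\otimes K_n$. Choose trivializations $E|_U\simeq U\times\mathbb G_a$, with coordinates $z$. For a large integer $b$, the schemes $\operatorname{Spec}\mathcal O[V][\pi^bz]$ glue to a graded model $\mathcal E$. Indeed, one only has to clear the denominators of the finitely many functions describing the transition maps and the group structure. Let $f$ be a multiple of $\phi$ by an integral power of $\pi$ which is regular on $\mathcal E$.

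In both cases, a point of $G'(K^t)$ lies in $\mathcal E^t$ exactly when its image lies in $H^t$. For $\mathbb G_m$ this holds because $z$ is a unit whenever $z^p$ is. For $\mathbb G_a$ it holds for large $b$, because over $U$ the group $G'$ has an equation $\psi(z)=h$ with $h\in K[U]$, which bounds $z$.

The form $\mathrm df$ is a unit times an invariant form. Let $\delta_0$ be the valuation of this invariant form relative to $\mathcal E$. It is finite, and restriction to $J$ shows that $\delta_0\leqslant v(p)$. If $\delta_0=0$, take for $H'$ the zero scheme of $f$. Assume from now on that $\delta_0>0$.

*Step 2: for every rational $\sigma\geqslant0$ there is a graded model $\mathcal E_\sigma$ of $E$ on which $\pi^{-\sigma}f$ is regular, with*
$$\mathcal E_\sigma^t=\{x\in\mathcal E^t:v(f(x))\geqslant\sigma\}.$$
Put $\mathcal E_0=\mathcal E$. For $J=\mathbb G_a$, apply Proposition 3.5 to $\pi^{-\sigma}f\in M_\sigma$.

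Let $J=\mathbb G_m$, put $\theta=\delta_0/2<v(p)$, and suppose first that $0<\sigma\leqslant\theta$. By 3.1, $\phi\equiv\chi^p$ modulo $\pi^\sigma$, for a character $\chi$ of $\mathcal E$ over $\mathcal O/\pi^{\sigma/p}$. Moreover $\chi=\sum_{i=0}^{p-1}\chi_i$, with $\chi_i$ of degree $i/p$.

On the subring of a graded $\mathbb F_p$-algebra formed by the degrees $i/p$, multiplication by $i$ in degree $i/p$ is a derivation $D$. It commutes with graded homomorphisms. Therefore
$$\xi=\pi^{-\sigma/p}D\chi/\chi$$
lies in $M_{\sigma/p}$. Apply Proposition 3.5 to its homogeneous components, and call the resulting model $\mathcal E'$.

On $\mathcal E'$ we have $D\chi=0$, so $\chi=\chi_0$. Additive functions vanish on $\mathbb G_m$, so $\mathbb G_m\to\mathcal E$ lifts to $\mathcal E'$. The character $\chi$ restricts to the identity of $\mathbb G_m$, so its differential vanishes nowhere. Hence adjoining $\pi^{-\sigma/p}(\chi_0-1)$ to $\mathcal O_{\mathcal E'}$ gives a smooth graded group scheme $\mathcal E_\sigma$. On it, $\phi\equiv1$ modulo $\pi^\sigma$.

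Conversely, on the set of tame points of $\mathcal E$ with $v(f)\geqslant\sigma$, we have $\chi\equiv1$ modulo $\pi^{\sigma/p}$. Lemma 2.3 shows first that the $\chi_i$ with $i\neq0$ vanish there, and then that the components of $\xi$ do. So these points belong to $\mathcal E_\sigma$.

Finally, let $\sigma\geqslant\theta$ and $0<\tau\leqslant\theta$. The identity
$$f(xy)=f(x)+f(y)+f(x)f(y)$$
shows that $\pi^{-\sigma-\tau}f$ belongs to the module $M_\tau$ of $\mathcal E_\sigma$. Proposition 3.5 then gives $\mathcal E_{\sigma+\tau}$. In particular, $\mathcal E_{2\delta_0}$ is reached with at most four applications of that proposition.

*Step 3: smoothness.* Let $\delta(\sigma)\geqslant0$ be the valuation of $\mathrm d(\pi^{-\sigma}f)$ relative to $\mathcal E_\sigma$. The principal congruence subgroup of $\mathcal E_\sigma$ modulo $\pi^\varepsilon$ [PY, 7.4] is a graded model with Lie algebra $\pi^\varepsilon\operatorname{Lie}\mathcal E_\sigma$. Its points satisfy $v(f)\geqslant\sigma+\varepsilon$. By Lemma 2.5 (ii), $\delta$ is therefore non-increasing.

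Suppose that $\delta=\delta(\sigma)>0$. By 3.1, $\pi^{-\sigma}f\equiv h^p$ modulo $\pi^\delta$, where $h$ vanishes modulo $\pi^{\delta/p}$ on the identity section. So $v(f)\geqslant\sigma+\delta$ already holds on the congruence subgroup modulo $\pi^{\delta/p}$. Lemma 2.5 (ii) now gives
$$\delta(\sigma+\delta(\sigma))\leqslant\delta(\sigma)/p.$$

Put $\sigma_0=0$ and $\sigma_{m+1}=\sigma_m+\delta(\sigma_m)$. Then $\delta(\sigma_m)\leqslant\delta_0/p^m$ and $\sigma_m\leqslant2\delta_0$. By monotonicity, $\delta(2\delta_0)=0$. The zero scheme $H'$ of $\pi^{-2\delta_0}f$ in $\mathcal E_{2\delta_0}$ is thus smooth. It is a graded model of $G'$, with tame points $G'(K^t)\cap\mathcal E^t$. ∎

## 5 Bounded families

**5.1 Ultraproducts** Consider a sequence of rings $R$ as above, and fix a non-principal ultrafilter on the index set. We suppress the index, and all assertions are understood to hold for almost all indices. The ultraproduct $R^*$ is a valuation ring with maximal ideal $\pi R^*$, algebraically closed residue field $k^*$, and fraction field $K^*$. For fixed $n$, define $R_n^*$ and $K_n^*$ in the same way.

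A scheme or morphism of finite presentation over one of these rings descends to a finitely generated subring, and so specializes to almost all indices. We call the sequences obtained in this way *bounded*. Flatness and smoothness pass to the specializations [EGA, IV, 11.2.6, 17.7.8]. Over fields, constructible properties pass in both directions. A polynomial of bounded degree, with arbitrary coefficients, in a fixed number of bounded functions is a bounded function.

Let $G$ be bounded, with a fixed $G^*$ over $K^*$. A sequence of graded models $H$ of $G$ is *bounded* if the following hold:

- the level $n$ is constant;
- $H_k$ is covered by a fixed number of charts $V$, whose generic fibers come from affine open subschemes $U^*\subset G^*$;
- each $R_n[V]$ is generated by a fixed number of bounded homogeneous functions, that is, by specializations of homogeneous elements of $K^*[U^*]\otimes K_n^*$.

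We may always add finitely many bounded homogeneous functions, regular on $V$, to the generators.

**5.2 Lemma** *Let $H$ be bounded. After shrinking the charts without changing their special fibers, each chart, with its generators, is the specialization of a smooth graded affine $R_n^*$-scheme $V^*$. The neutral component $H^\circ$ is bounded. So is the number of components of $H_k^\mu$, for every subgroup scheme $\mu\subset\mu_n$.*

PROOF. Let $A^*$ be the $R_n^*$-algebra generated by the given functions in $K^*[U^*]\otimes K_n^*$. It is flat and of finite type over a valuation ring, hence of finite presentation [RG, I, 3.4.7]. Its specializations are flat and have the prescribed generators and generic fibers. They are therefore the rings $R_n[V]$.

The special fiber of $\operatorname{Spec}A^*$ is smooth, since its specializations are. So $\pi$ is invertible on the non-smooth locus. As $A^*$ is integral over its part of degree zero, some $s\equiv1\pmod\pi$ of degree zero vanishes on that locus. Take $V^*=\operatorname{Spec}A^*[1/s]$.

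The components of $V_k$ and $V_k^\mu$ correspond to those of $V^*_{k^*}$ and its fixed scheme, which bounds their number. To get charts of $H^\circ$, invert a lift of degree zero of the idempotent defining $V_k\cap H_k^\circ$. ∎

**5.3 Proposition** *The model in Lemma 4.1 is bounded if $H$ and the extension $E$ are. If $p$ is constant, the model $H'$ in Proposition 4.2 can be chosen bounded if $H$ and the isogeny $u$ are.*

PROOF. In Lemma 4.1, choose the rational section over $K^*$. The closures of $D_\pm^*$ in $V^*$ are flat of finite presentation, so they specialize to the closures of $D_\pm$. Their special fibers are then Cartier divisors. Hence they are themselves Cartier near the special fiber [EGA, IV, 11.3.8].

Their ideals are graded. So finitely many stable principal open subschemes, covering the special fiber, carry homogeneous equations for them. Over these the model of $E$ has charts $\operatorname{Spec}R_n[V][z^{\pm1}]$, with $z$ bounded and homogeneous.

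Next consider Proposition 3.5, with $H$ bounded and a fixed number of $\xi_i$ represented on the charts by bounded functions. No bound on $\tau\in n^{-1}\mathbb Z$ is assumed. By Lemma 5.2, the retraction $\rho$ in Lemma 3.4 can be chosen on $V^*$. So $C$ and $\ell$ are bounded, and hence so is the new level. The $\ell$ generators of $\Lambda$ are represented by $\pi^{-\tau}$ times polynomials of degree $\leqslant2C$. Thus $H[\Lambda]$ is bounded.

Now follow the proof of Proposition 4.2. The group $E$ and the map $\phi$ can be formed over $K^*$. The model $\mathcal E$ is bounded: for $J=\mathbb G_m$ this was shown above, and for $J=\mathbb G_a$ we choose the coordinates $z$ over the $U^*$.

The numbers $\theta$ and $\theta/p$ have bounded denominators. The functions $\chi^{\pm1}=\rho(\phi^{\pm1})$ have bounded lifts, and hence so do $\chi_0$ and the components of $\xi$. The model $\mathcal E_{2\delta_0}$ is obtained by at most four applications of Proposition 3.5 and at most one further adjunction of a bounded function. It is therefore bounded. Restricting its generators to $G'$ shows that $H'$ is bounded. ∎

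## 6 Proofs of Theorems 1.2 and 1.3

We use the following standard fact [BLR, 7.4 and 10.1]: a semi-abelian scheme over the valuation ring $O_L$ of a finite extension $L/K$ is the neutral component of the Néron model of its generic fiber.

**6.1 A Weil restriction** Let $L/K$ be Galois of degree $e$, where $e$ is $1$ or a power of $p$. Let $\mathcal S$ be a semi-abelian $O_L$-scheme with generic fiber $G_L$. For a uniformizer $\pi_L$, put
$$y=\pi_L\otimes\pi^{-1/e},\qquad T=R_e[y]\subset L\otimes_KK_e.$$
The Eisenstein equation of $\pi_L$ shows that $T$ is free over $R_e$ on $1,y,\dots,y^{e-1}$. It also shows that $T\otimes k=k[y]/(y^e-c)$ with $c\in k^\times$, so this ring is local. The ring $T\otimes_{R_e}\mathcal O$ is graded, and its homogeneous elements are the $x\otimes\pi^\alpha$ with $x\in L$ and $v(x)+\alpha\geqslant0$. Hence
$$H_0=\operatorname{Res}_{T/R_e}(\mathcal S\otimes_{O_L}T)$$
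is a graded model of $\operatorname{Res}_{L/K}G_L$ with connected special fiber.

The valuation ring of $LK_d=L\otimes K_d$ is stable under $\operatorname{Gal}(K_d/K)$. So it is spanned by homogeneous elements, and lies in $T\otimes\mathcal O$. On the other hand, $T\otimes\mathcal O$ is integral over $R$. It follows that
$$H_0^t=\bigcup_d\mathcal S(O_{LK_d}).$$

**6.2 Proposition** *For each $g$ there is an integer $M\geqslant1$ with the following property. For every $K$ and every semi-abelian $K$-variety $G$ of dimension $g$, there are a divisor $a$ of $M$ not divisible by $p$, a totally wild finite Galois extension $L/K_a$ (possibly trivial) over which $G$ has semi-abelian reduction, and a valuation $\nu$ on $\operatorname{Lie}G$ with values in $M^{-1}\mathbb Z$, such that whenever $a\mid d$:*

(i) *$\operatorname{Lie}\mathcal G(d)$ is spanned by the $\pi^{-\alpha}X$ with $X\in\operatorname{Lie}G$, $\alpha\in d^{-1}\mathbb Z$ and $\alpha\leqslant\nu(X)$;*

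(ii) *the kernel of $\Phi(G_{K_d})\to\Phi(G_{LK_d})$ has order at most $M$.*

PROOF. If $M$ works for $G$, then so does every multiple of $M$. Were the proposition false, there would be a sequence of pairs $(K,G)$ such that $i!$ does not work for the $i$-th pair. So it suffices to show that, for any sequence, a single $M$ works for almost all indices.

The assertions pass to direct factors. Let $A$ be the abelian quotient of $G$. Since $(A\times A^\vee)^4$ has a principal polarization [Za], we may replace $G$ by $G\times A^3\times(A^\vee)^4$ and assume that $A$ is principally polarized. We may also assume that the dimensions of $A$ and $G$ are constant.

Choose $m\in\{3,4\}$ invertible in $k$. Let $L$ be the splitting field of $A[m]$ and of the maximal torus of $G$. Finite subgroups of $\mathrm{GL}_r(\mathbb Z)$ form finitely many conjugacy classes. So we may assume that $m$, the Galois group of $L/K$, and its action on the character lattice are constant.

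Then $G$ is bounded. Indeed, the principally polarized abelian varieties of a given dimension are pulled back from one family of finite type over $\mathbb Z$ [GIT, Proposition 7.3]. The extension $G$ is given by an equivariant homomorphism from the fixed lattice to $A^\vee(L)$. The ultraproducts of these data define $G^*$.

For a bounded $a$, the extension $LK_a/K_a$ is totally wild. Rename it $L/K_a$, and let $e$ be its degree. If $e>1$, then $p$ is bounded, hence constant. In that case we enlarge $a$ by a bounded factor, so that the Galois group acts through a $p$-group on $\mu_p(\bar K)$, on $G[p](\bar K)$, and on the characters of the multiplicative part of $G[p]$.

A commutative infinitesimal unipotent group is an iterated extension of copies of $\alpha_p$. So, over $K_a$, the group $G[e]$ has a composition series whose factors are of the kinds allowed in Proposition 4.2. For the rest of the proof, graded models are taken relative to the base field $K_a$.

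The moduli space of principally polarized abelian varieties with full level $m$ structure has a proper compactification over $\mathbb Z[\zeta_m,1/m]$, over which the universal family extends to a semi-abelian scheme [FC, IV, 6.7 and 6.9]. The valuative criterion, applied to $O_L^*$, gives a bounded semi-abelian model of $A_L$. Applying Lemma 4.1 and Proposition 5.3 over $O_L$, at level one, we get a bounded semi-abelian model $\mathcal S$ of $G_L$.

The model $H_0$ of 6.1 is then bounded. Since $T\otimes k$ is local, the Weil restrictions of charts of $\mathcal S$ cover its special fiber. Their rings are generated by the coordinates, in the basis $(y^i)$, of the given generators.

Put $B_0=\operatorname{Res}_{L/K_a}G_L$, and let $G_1$ be the kernel of the trace $B_0\to G_{K_a}$. It is a form of $G^{e-1}$, hence semi-abelian. Addition gives an isogeny
$$u:B=G_{K_a}\times G_1\to B_0$$
with kernel $G[e]$. We factor it into a fixed number of isogenies of degree $p$. These are bounded, since subgroup schemes of $G[e]$ are given by subspaces of a Hopf algebra of fixed dimension.

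Starting with $H_0$, apply Proposition 4.2 to these isogenies in turn, passing to the neutral component each time. By 5.2 and 5.3 we obtain a bounded graded model $H$ of $B$, such that $H^t$ has bounded index in
$$\Sigma=\{x\in B(K^t):u(x)\in H_0^t\}.$$

Let $a\mid d$, and let $\mathcal B(d)$ be the Néron model of $B_{K_d}$. By 6.1, $\Sigma\cap B(K_d)$ is the inverse image of the kernel of $\Phi(B_{K_d})\to\Phi(G_{LK_d})$. In particular, it contains $\mathcal B(d)^\circ(R_d)$. By Lemma 2.5 (i), $H_{(d)}$ is open in $\mathcal B(d)$. By Lemmas 2.4 and 5.2, its number of components is bounded independently of $d$. This proves (ii).

For $X\in\operatorname{Lie}G$, put $\nu(X)=\sup\{\alpha:\pi^{-\alpha}X\in\operatorname{Lie}H\}$. Its values have bounded denominator, since $a$ and the level of $H$ are bounded. Lemma 2.4 gives
$$\operatorname{Lie}\mathcal G(d)=\operatorname{Lie}H\cap(\operatorname{Lie}G\otimes K_d).$$
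This lattice is stable under $\operatorname{Gal}(K_d/K)$, so it is spanned by eigenvectors $\pi^{-\alpha}X$. This proves (i). ∎

**6.3 Lemma** *Every $k$-point $x$ of the unipotent radical of $\mathcal G_k^\circ$ maps to zero in $\mathcal G(d)_k$ for all sufficiently large $d$.*

PROOF. The unipotent radical is an affine space. So there is a morphism $\gamma:\mathbb A^1_k\to\mathcal G^\circ$ with $\gamma(0)=0$ and $\gamma(1)=x$. By Jouanolou's device, the quasi-projective scheme $\mathcal G^\circ$ has a vector bundle torsor $W$ with affine total space. The morphism $\gamma$ lifts to $W$.

Since $W$ is smooth and affine over $R$, this $k[s]$-point lifts to the ring $R[s]^\dagger$ of overconvergent power series [MW, Theorem 2.5]. For large $d$, its finitely many coordinates converge on the disc $v(s)\geqslant-1/d$. We thus get a point of $G(K_d\langle s'\rangle)$, where $s'=\pi^{1/d}s$.

The homomorphism $R_d\to R_d\langle s'\rangle$ is regular, hence a filtered colimit of smooth homomorphisms [Po]. By the Néron mapping property, our point extends to $\mathcal G(d)(R_d\langle s'\rangle)$. Its values at $s'=0$ and $s'=\pi^{1/d}$ have the same reduction. These reductions are the images of $0$ and $x$. ∎

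*6.4 Proof of Theorem 1.3* Take $M$ from Proposition 6.2, and put $N=M\cdot M!$. We use two facts from [Ed, §§4–5]; see also [HN, Chapter 6]. For $d\mid d'$, the model $\mathcal G(d)$ is the fixed scheme of the Galois group on the Weil restriction of $\mathcal G(d')$. The kernel $U_d$ of $\mathcal G_k\to\mathcal G(d)_k$ is smooth, connected and unipotent.

(a) Taking Galois invariants shows that 6.2 (i) holds for every $d$. Since $K$ is complete and discretely valued, $\nu$ has an orthogonal basis $X_1,\dots,X_g$. Normalize it so that $0\leqslant\nu(X_i)<1$. Then
$$\operatorname{Lie}\mathcal G(d)=\bigoplus_iR_d\,\pi^{-\lfloor d\nu(X_i)\rfloor/d}X_i.$$
So the jumps are the numbers $\nu(X_i)\in M^{-1}\mathbb Z$.

(b) The same formula gives $\dim U_d=\#\{i:dj_i\geqslant1\}$. For $d\geqslant M$ this is the number of non-zero jumps. Since $U_d\subset U_{d'}$ when $d\mid d'$, all the $U_d$ with $d\geqslant M$ coincide. By Lemma 6.3 they equal the unipotent radical.

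(c) Let $\Phi_d$ be the $p$-primary torsion of $\Phi(G_{K_d})$. For $d\mid d'$, restriction and trace identify $\Phi_d$ with the invariants of $\operatorname{Gal}(K_{d'}/K_d)$ in $\Phi_{d'}$. Let $N'$ be the part of $N$ prime to $p$. It suffices to show that $\operatorname{Gal}(K^t/K_{N'})$ acts trivially on $\Phi_d$ whenever $d$ is divisible by the integer $a$ of 6.2.

The cokernel of $\Phi(G_L)\to\Phi(G_{LK_d})$ is killed by a power of $d$. This is clear for split tori. For abelian varieties with semi-abelian reduction, $\Phi$ is the cokernel of the monodromy pairing, which base change multiplies by the ramification index [SGA7, IX, 10.3.5 and 11.5]. The case of $G_L$ follows by the snake lemma.

Hence $\Delta=\operatorname{Gal}(K^t/K_a)=\operatorname{Gal}(LK^t/L)$ acts trivially on the image of $\Phi_d$ in $\Phi(G_{LK_d})$. By 6.2 (ii), the subgroup $\Delta^{M!}$ acts trivially on the kernel too. It therefore acts on $\Phi_d$ through a $p$-group, and so acts trivially. Finally, $\Delta^{M!}$ contains $\operatorname{Gal}(K^t/K_{N'})$. ∎

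Corollary 1.4 follows at once from (a) and (b).

*6.5 Proof of Theorem 1.2* We show that $c(g)=N^2$ works. Let $d\geqslant N^2$. The group $\Phi(G_{K_d})$ is a direct sum of cyclic groups. So it suffices to lift each element $\varphi$ of prime power order $q$ to a point of $\mathcal G(d)_k$ killed by $q$. If $p\nmid q$, this is possible because $\mathcal G(d)_k^\circ(k)$ is $q$-divisible.

Let $q$ be a power of $p$, and put $a=\gcd(d,N)$, so that $d/a\geqslant N$. Let $I$ be the image of $\mathcal G(a)_k^\circ$ in $\mathcal G(d)_k^\circ$. By Theorem 1.3 (b), applied to $G_{K_a}$, the group $I$ is semi-abelian. Thus $I(k)$ is divisible.

By Theorem 1.3 (c), $\varphi$ comes from an element of order $q$ of $\Phi(G_{K_a})$. Lift that element to $\mathcal G(a)_k(k)$, and let $x$ be the image of the lift in $\mathcal G(d)_k(k)$. Then $qx\in I(k)$, so $qx=qz$ for some $z\in I(k)$. The point $x-z$ lifts $\varphi$ and is killed by $q$. ∎

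## 7 Examples

**7.1** Dimension alone does not bound the denominators of the jumps of a unipotent group. Let $\operatorname{char}K=p$ and $r\geqslant1$. Let $U\subset\mathbb G_a^2$ be defined by
$$x-x^p=\pi y^{p^r}.$$
A $K_d$-point with $v(x)<0$ would satisfy $pv(x)=1+p^rv(y)$, which is impossible in $d^{-1}\mathbb Z$. So all $K_d$-points have $v(x)\geqslant0$ and $v(y)\geqslant-\lfloor d/p^r\rfloor/d$.

The coordinates $x$ and $\pi^{\lfloor d/p^r\rfloor/d}y$ thus define a smooth model containing all these points. It is the Néron model [BLR, 7.1, Theorem 1], and the jump of $U$ is $1/p^r$. Each of these groups is a cover of $\mathbb G_a$ of degree $p$. This shows that bounding the degree of the isogeny would not suffice in Section 5.

**7.2** The integer $N(g)$ must grow with $g$. For a separable extension $L/K$ of degree $e$, the torus $\operatorname{Res}_{L/K}\mathbb G_m$ has jumps $0,1/e,\dots,(e-1)/e$; see [Ov]. For a totally wild Galois extension, this can be read off from the basis $\pi^{-i/e}\pi_L^i$ of $\operatorname{Lie}H_0=T$ in 6.1. Taking products with split tori, we see that $N(g)$ is divisible by every integer $e\leqslant g$. It would be interesting to know the smallest possible values of $N(g)$ and $c(g)$.
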